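\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,booktabs,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fB}{\mathfrak{B}}
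\newcommand{\At}{\widetilde{\mathbb{A}}{}^{+}}
\newcommand{\Ainf}{\mathbb{A}_{\mathrm{inf}}}
\newcommand{\AinfL}{\mathbb{A}_{\mathrm{inf},L}}
\newcommand{\Acris}{\mathbb{A}_{\mathrm{cris}}}
\newcommand{\Bcris}{\mathbb{B}_{\mathrm{cris}}}
\newcommand{\BdR}{\mathbb{B}_{\mathrm{dR}}}
\newcommand{\Cb}{C^\flat}
\newcommand{\tth}{\widetilde{\theta}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\ab}{\mathrm{ab}}

\title{Formal groups and Wach modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $L/K$ be a finite Galois extension of $p$-adic local fields, and put $h=[L:\Qp]$.
From the exponential periods of a formal group of height $h$ we construct a subring
$S\cong W(\mathbb{F}_{p^h})[[X_0,\dots,X_{h-1}]]$ of $\Ainf$ which is stable under $\varphi$ and $\Gal_K$.
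The Galois group acts through a subgroup $\Gamma$ of the Morava stabilizer group.
We prove that lattices in representations of $\Gal_K$ that are crystalline over $L$, with weights in any given interval,
are equivalent to finite free Wach modules over a Frobenius translate of $S$.
There is no hypothesis on $p$ or on the ramification, and no analyticity hypothesis.
We also prove that a de Rham representation has finite height over $S$ if and only if it becomes crystalline over a finite abelian extension of $L$.
This extends the theorems of Wach, Colmez and Berger to all $p$-adic local fields and all potentially crystalline representations,
and gives the classification anticipated by Kisin and Ren.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main theorem}
Fontaine conjectured that crystalline representations of an unramified $p$-adic field have finite height \cite{Fon90}:
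their $(\varphi,\Gamma)$-modules should descend to a ring of power series.
Work of Wach \cite{Wac96}, Colmez \cite{Col99} and Berger \cite{Ber04} proved this and identified crystalline lattices with \emph{Wach modules}.
These describe a lattice, with its entire Galois action, by finitely many matrices over a regular local ring.
They are a basic tool in Iwasawa theory and in the $p$-adic Langlands correspondence for $\GL_2(\Qp)$ \cite{BB10}.

The theory has two restrictions. It does not cover ramified fields in general, for lack of a suitable integral coefficient ring
(see \cite[p.~393]{Wac96} and \cite{Wat26}). Over $\Qp$, it covers only those potentially crystalline representations that become crystalline over an abelian extension.
Kisin and Ren \cite{KR09} treated ramified fields $K$ using Lubin--Tate groups, but only for $K$-analytic representations,
whose weights vanish at all embeddings but one.
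In their introduction they suggested that a classification of all crystalline representations would need
higher-dimensional subrings of $W(\Cb)$, built from the periods of all conjugates of the Lubin--Tate group.
Berger \cite{Ber13} studied such a ring for unramified $K$ and obtained reflexive sheaves on an open polydisc.
He observed that the perfection of his ring does not embed into the period rings, which kept him from studying \'etale modules.
Recently Kiyohara \cite{Kiy26} built $(\varphi,\Gamma)$-modules from the exponential periods of one-dimensional formal groups.
He asked whether crystalline lattices have finite free models over his period algebra, or over another natural ring attached to the formal group \cite[\S6.2]{Kiy26}.

In this paper we construct a power series ring that removes both restrictions.
Fix a finite Galois extension $L/K$ of finite extensions of $\Qp$, and set
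\[h=[L:\Qp],\qquad q=p^h,\qquad W=W(\Fq),\qquad F=W[1/p].\]
Let $L_\infty/L$ be the abelian extension with group $L^\times/p^{\ZZ}$, and put $\Gamma=\Gal(L_\infty/K)$.
We will construct a subring
\[S=W[[X_0,\dots,X_{h-1}]]\subset\Ainf^{\Gal_{L_\infty}}\]
stable under $\varphi$ and $\Gamma$.
The rings $S_n=\varphi^{-n}(S)$ increase with $n$ and are all equivariantly isomorphic to $S$.
For large $n$, the ring $S_n$ contains a generator $\mu$ of $([\epsilon]-1)\Ainf$ and the quotient $\xi=\varphi(\mu)/\mu$.
A \emph{Wach module} over $S_n$ with weights in $[a,b]$ is a finite free $S_n$-module $N$ with commuting semilinear actions of $\varphi$ and $\Gamma$
such that $\xi^bN\subset S_n\varphi(N)\subset\xi^aN$ and $\cO_L^\times\subset\Gamma$ acts trivially on the fiber at the origin
(Definition \ref{def:wach}).

\begin{introthm}[Theorem \ref{thm:main}]\label{intro:main}
Let $a\le b$ be integers, and let $n$ be sufficiently large in terms of $L$ and $b-a$. Then
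\[N\mapsto(N\otimes_{S_n}W(\Cb))^{\varphi=1}\]
is an equivalence from the category of Wach modules over $S_n$ with weights in $[a,b]$
to the category of $\Zp$-lattices in representations of $\Gal_K$ that are crystalline over $L$ and have weights in $[a,b]$.
\end{introthm}

The case $L=K$ classifies all crystalline lattices of an arbitrary $K$. The bound on $n$ does not depend on the rank.
Theorem \ref{thm:main} also treats representations that become crystalline over any finite layer of $L_\infty$.

The single ring $S$ suffices for all weights and all layers if one only asks for a model.
We say that a lattice $T$ has \emph{finite height over $S$} if $T\otimes W(\Cb)$ has a basis which is fixed by $\Gal_{L_\infty}$
and whose $S$-span is stable under $\varphi$ and $\Gamma$.

\begin{introthm}[Theorem \ref{thm:height}]\label{intro:height}
A lattice in a de Rham representation $V$ of $\Gal_K$ has finite height over $S$
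if and only if $V$ becomes crystalline over a finite abelian extension of $L$.
In particular, $V$ is potentially crystalline if and only if it has finite height for some $L$.
\end{introthm}

Here are some cases of Theorem \ref{intro:height}.
\begin{center}\small
\begin{tabular}{@{}llcl@{}}
\toprule
Fields & $\Gamma$ & $\dim S$ & Representations covered\\
\midrule
$K=L=\Qp$ & $\Zp^\times$ & $2$ & crystabelline (classical)\\
$K=L$ unramified & $\cO_K^\times$ & $h+1$ & crystabelline, analytic or not\\
$K=L$ arbitrary & $K^\times/p^{\ZZ}$ & $h+1$ & crystabelline, analytic or not\\
$K=\Qp$, $[L:\Qp]=2$ & nonabelian & $3$ & of type induced from $L$\\
\bottomrule
\end{tabular}
\end{center}
For odd $p$, the last row includes every two-dimensional representation of $\Gal_{\Qp}$ of supercuspidal type.

Crystalline lattices over ramified fields have other classifications, but in these the Galois action is defined over rings that are not Noetherian.
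This is so for Breuil--Kisin modules with their additional structure \cite{Kis06,Liu10}, for prismatic $F$-crystals \cite{BS23},
and for Watanabe's Wach modules over a perfect ring \cite{Wat24}.
Other multivariable theories are rational \cite{Ber16}, or concern \'etale modules and their overconvergence at the perfectoid level \cite{BHHMS,Du26}.

\subsection{Overview of construction}
Let $H$ be the formal group over $\Zp$ that becomes the Lubin--Tate group of $(F,p)$ over $W$.
The algebra $\cA=W[[t_0,\dots,t_{h-1}]]$, with $\varphi(t_k)=t_{k+1}$ and $t_h=[p]_H(t_0)$, is the one studied in \cite{Ber13} and \cite[\S8]{Kiy26}.
We enlarge it by setting
\[X_0=t_0,\qquad X_k=\frac{t_k-t_0^{p^k}}{p}\quad(1\le k\le h-1).\]
The effect is that $\varphi^h$ maps $S/p$ into $\Fq[[X_0]]$.
The completed perfection of $S$ is therefore the ring of Witt vectors of $\Fq[[Y^{1/p^\infty}]]$, which has only one variable.
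This removes the obstacle met in \cite{Ber13}.

The ring $S$ depends only on $h$, and the whole automorphism group of the special fiber of $H$ acts on it.
The Lubin--Tate group of $L$ has the same special fiber as $H$ over $\Fpbar$.
Its reduced exponential period gives an embedding $S\subset\Ainf$ under which $\Gal_K$ acts through these automorphisms.
The completed perfection of $S$ then becomes $\At=\Ainf^{\Gal_{L_\infty}}$.

\subsection{Proof strategy of Theorem \ref{intro:main}}
As in \cite{Wat24}, the theorem of Bhatt and Scholze \cite{BS23} attaches to a crystalline lattice a finite free $\At$-module $M$.
The problem is to descend $M$ to some $S_n$.
A contraction argument reduces this to descending $M$ modulo a power of $\mu\xi$.
After inverting $p$, the module $M$ is constant modulo powers of $\mu$, and it is given by a filtration defined over $L$ modulo powers of $\xi$.
Both descriptions make sense over $S_n$, because we show that $S_n/\xi$ contains $\cO_L$.
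We then descend the integral structure by $p$-adic approximation.
Since $M$ can be recovered from $\varphi^*M$ and the filtration, a descending induction bounds the level $n$.

\subsection{The undilated period algebra}
For $K=\Qp$ and $L=F$, the ring $\cA$ and the group $\Gamma$ are those of \cite[\S8]{Kiy26}.
Theorem \ref{intro:height} then supplies models of the kind asked for there, over the dilatation $S$ of $\cA$.
For formal groups of absolute height at least two, we show that the period algebra itself does not suffice (Proposition \ref{prop:negative}).

\subsection*{Outline}
Section \ref{sec:ring} constructs $S$.
Section \ref{sec:galois} constructs the Galois action and the element $\mu$.
Section \ref{sec:V} shows that Wach modules give crystalline lattices, fully faithfully.
Section \ref{sec:N} carries out the descent and proves Theorem \ref{intro:main}.
Section \ref{sec:height} proves Theorem \ref{intro:height}.

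\subsection*{Notation}
Let $C$ be the completion of $\Qpbar$, let $\Ainf=W(\cO_{\Cb})$, and let $\theta:\Ainf\to\cO_C$ be Fontaine's map.
Put $\tth=\theta\circ\varphi^{-1}$, and let $\epsilon\in\cO_{\Cb}$ be given by a compatible system of primitive $p$-power roots of unity.
We write $\breve W=W(\Fpbar)$ and $\breve F=\breve W[1/p]$, with Frobenius $\sigma$.
The notation $k[[Y^{1/p^\infty}]]$ means the completed perfection of $k[[Y]]$.
We use the standard properties of $\Bcris$ and $\BdR$ from \cite{Fon94}.

A \emph{lattice} is a finite free $\Zp$-module with a continuous Galois action.
The \emph{weights} of a de Rham representation $V$ are the jumps of the filtration on $\mathbb{D}_{\mathrm{dR}}(V)$, so $\Qp(-1)$ has weight $1$.
Bases are row vectors. If $\varphi(e)=eP$ and $\gamma(e)=eG_\gamma$, then $\varphi$ and $\gamma$ commute exactly when $G_\gamma\gamma(P)=P\varphi(G_\gamma)$.

\section{The base ring}\label{sec:ring}
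In this section we define $S$, embed it into a perfect ring $\At$, and show that the rings $\varphi^{-n}(S)$ approximate $\At$.
Only the integer $h$ is involved.

\subsection{The period algebra and its dilatation}
Let $H$ be the formal group over $\Zp$ with logarithm $\ell(T)=\sum_{n\ge0}T^{q^n}/p^n$.
Over $W$ it is a Lubin--Tate group for the uniformizer $p$.
Thus $[p](T)\equiv T^q\pmod p$, and $[w]^\sigma=[\sigma(w)]$ for $w\in W$.
Let $G$ be its special fiber. The endomorphisms of $G$ over $\Fpbar$ are defined over $\Fq$, and they form the maximal order
\[\cO_{\cD}=\bigoplus_{k=0}^{h-1}W\Pi^k,\qquad \Pi(T)=T^p,\quad \Pi w=\sigma(w)\Pi,\quad \Pi^h=p,\]
of a central division algebra $\cD$ of dimension $h^2$ over $\Qp$ \cite{Haz78}.
The group $\Gal(F/\Qp)$ acts on the coefficients.
The maps $a\mapsto\tau(a)c$, with $\tau\in\Gal(F/\Qp)$ and $c\in\cO_{\cD}^\times$, form the extended Morava stabilizer group $\GG$.
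It acts faithfully on $\Fq[[Y]]$, by $\tau$ on $\Fq$ and by $Y\mapsto c(Y)$.

Put $\cA=W[[t_0,\dots,t_{h-1}]]$. For $a=\sum a_k\Pi^k\in\cO_{\cD}$, let
\[x_a=[a_0](t_0)+_H\cdots+_H[a_{h-1}](t_{h-1}).\]
In the language of \cite[\S3.3]{Kiy26}, $\cA$ is the formal group ring of the left $W$-module $\cO_{\cD}$.
A semilinear endomorphism $\lambda$ of this module induces a semilinear ring endomorphism of $\cA$ with $x_a\mapsto x_{\lambda(a)}$.
We obtain an action of $\GG$, and a commuting endomorphism $\varphi$ induced by $a\mapsto\Pi a$.
The homomorphism
\[\cA\to\Fq[[Y]],\qquad x_a\mapsto a(Y),\]
is $\GG$-equivariant and carries $\varphi$ to the $p$-th power map.
Its kernel $\fp=(p,t_k-t_0^{p^k})$ is therefore stable under $\varphi$ and $\GG$, and so is the ring $\cA[\fp/p]$.

\begin{definition}
Put $X_0=t_0$ and $X_k=(t_k-t_0^{p^k})/p$ for $1\le k<h$. We let
\[S=W[[X_0,\dots,X_{h-1}]]\]
be the completion of $\cA[\fp/p]$ at the ideal $(p,X_0,\dots,X_{h-1})$.
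We write $\fa=(X_0,\dots,X_{h-1})$ and $R=W[[X_0]]\subset S$.
\end{definition}

Both $\varphi$ and $\GG$ preserve the kernel of the augmentation $\cA[\fp/p]\to W$. Hence they extend to $S$ and preserve $\fa$.
The construction is modeled on the universal vector extension of $H$, which receives a map from the universal cover \cite[\S3.2]{SW13}.
We will not use this interpretation.

\begin{lemma}\label{lem:contract}
For every $c\ge0$ we have $\varphi^{hc}(S)\subset R+p^cS$.
\end{lemma}
\begin{proof}
We have $\varphi^h(t_k)=[p](t_k)$, so $\varphi^h(R)\subset R$. The derivative of $[p]$ is divisible by $p$. For $k\ge1$ this gives
\[p\,\varphi^h(X_k)=[p](X_0^{p^k}+pX_k)-[p](X_0)^{p^k}\equiv[p](X_0^{p^k})-[p](X_0)^{p^k}\pmod{p^2S},\]
and the right side lies in $pR$. This proves the case $c=1$, and the general case follows by induction.
\end{proof}

\subsection{The period embedding}
Put $\At=W(\Fq[[Y^{1/p^\infty}]])$, with its natural actions of $\varphi$ and $\GG$ and its augmentation $\At\to W$.
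A topologically nilpotent $y\in\At/p$ has a unique lift $\{y\}$ with $\varphi^h\{y\}=[p](\{y\})$,
namely $\lim_n[p^n]([y^{1/q^n}])$; see \cite[\S9.2]{Col02} or \cite[\S3.2]{Kiy26}.

\begin{proposition}\label{prop:embed}
The assignment $t_k\mapsto\varphi^k\{Y\}$ defines an injective homomorphism $S\to\At$, compatible with $\varphi$, $\GG$ and the augmentations.
The induced map $\breve W[[X_0,\dots,X_{h-1}]]\to W(\Fpbar[[Y^{1/p^\infty}]])$ is also injective.
\end{proposition}
\begin{proof}
By uniqueness of the lift, $x_a$ maps to $\{a(Y)\}$. Hence $\cA\to\At$ is equivariant and sends $\fp$ into $p\At$.
The images of the $X_k$ have augmentation zero, so they are topologically nilpotent and the map extends to $S$.

Its kernel $I$ is a prime ideal contained in $\fa$ and stable under $\cO_{\cD}^\times$.
The cotangent space of the regular local ring $S_\fa$ is the left $F$-vector space $\cD$, on which $\cO_{\cD}^\times$ acts by right multiplication.
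Since $F$ splits $\cD$, this group is Zariski dense in $\GL_h$ over $F$.
It therefore acts irreducibly on each $\fa^mS_\fa/\fa^{m+1}S_\fa$.
Suppose $I\ne0$, and let $m$ be maximal with $IS_\fa\subset\fa^mS_\fa$.
Irreducibility and Nakayama's lemma give $IS_\fa=\fa^mS_\fa$. Then $X_0\in I$, which is absurd.
The same proof works over $\breve W$, with $\cO_{\cD}^\times$ acting $\breve W$-linearly.
\end{proof}

For the subring $\cA$, injectivity is contained in \cite[Corollary 3.7]{Ber13} and \cite[\S7.3]{Kiy26}.

\subsection{Approximation}
We view $S$ as a subring of $\At$, and put $S_n=\varphi^{-n}(S)$ and $R_n=\varphi^{-n}(R)$.
Then $S_n\subset S_{n+1}$ and $R_n\subset R_{n+h}$. Lemma \ref{lem:contract} gives
\begin{equation}\label{eq:approx}
S_n\subset R_m+p^cS_m\qquad(m\ge n+hc).
\end{equation}
We also write $\fa$ for the augmentation ideal of $S_n$, and $x(0)$ for the augmentation of $x$.

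\begin{lemma}\label{lem:approx}
Let $\omega\in S_n$ be a nonunit outside $p\At$, and let $c\ge1$.
Put $\overline A=\At/(p^c,\omega)$, and let $\overline R_m$ be the image of $R_m$ in $\overline A$.
\begin{enumerate}
\item For $m\ge n+hc$, the ring $\overline R_m$ contains the image of $S_n$, and $\overline A$ is faithfully flat over $\overline R_m$.
\item Each element of $\overline A$ lies in $\overline R_m$ for all large $m$.
\item For $m\ge n+hc$, we have $S_n\cap(p^c,\omega)\At\subset(p^c,\omega)S_m$.
\end{enumerate}
Moreover, $S_n/\omega$ and $\At/\omega$ are $p$-torsion free.
\end{lemma}
\begin{proof}
The last assertion holds because $S_n$ and $\At$ are domains in which $p$ is a prime element not dividing $\omega$.
Let $m\ge n+hc$, and choose $\omega'\in R_m$ with $\omega'\equiv\omega\pmod{p^cS_m}$.
Each inclusion $R_j\subset R_{j+h}$ is finite free, so $R'=\bigcup_kR_{m+hk}$ is faithfully flat over $R_m$.
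The ring $R'/p$ is the perfection of $\Fq[[Y]]$.
Hence $R'/\omega'\to\At/\omega'$ is a map of $p$-torsion free rings which is bijective modulo $p$. It follows that $R'/(p^c,\omega')=\overline A$.
Thus $\overline A$ is faithfully flat over $R_m/(p^c,\omega')$, and the latter ring equals $\overline R_m$.
All three statements now follow from \eqref{eq:approx}.
\end{proof}

\section{The Galois action}\label{sec:galois}
We now bring in the extension $L/K$.
We embed $\At$ into $\Ainf$ so that $\Gal_K$ acts through $\GG$, construct $\mu$, and study the quotient $S_n/\xi$.

\subsection{The tower $L_\infty$}
Let $e$ and $f$ be the ramification index and residue degree of $L$, so that $h=ef$, and let $k_L$ be its residue field.
Choose a uniformizer $\pi$. Let $\cL$ be the Lubin--Tate group with $[\pi](T)=\pi T+T^{p^f}$, and let $\chi:\Gal_L\to\cO_L^\times$ be its character.
Put $\AinfL=\Ainf\otimes_{W(k_L)}\cO_L$, with $\varphi_L=\varphi^f\otimes1$, with $\theta_L=\theta\otimes1$, and with the diagonal action of $\Gal_K$.
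It contains $\cO_{\breve L}=\breve W\otimes_{W(k_L)}\cO_L$.

Let $(\alpha_n)$ generate the $p$-adic Tate module of $\cL$ over $\cO_L$.
Its exponential period is $u=\lim_n[p^n]_{\cL}(\widetilde\alpha_n)$, where $\widetilde\alpha_n\in\AinfL$ is any lift of $\alpha_n$.
We recall its properties from \cite[\S1]{KR09} and \cite[\S\S2.2, 3.2, 4.2]{Kiy26}. We have
\[\varphi_L(u)=[\pi](u),\qquad g(u)=[\chi(g)](u)\quad(g\in\Gal_L).\]
The point $\theta_L(\varphi_L^{-1}u)$ is a nonzero $\pi$-torsion point.
If $\bar u\in\cO_{\Cb}$ is the reduction of $u$, then $\Fpbar[[\bar u^{1/p^\infty}]]$ is the tilt of the completed ring of integers of $L^\ab$.

Let $g\in\Gal_K$. The conjugate $\cL^g$ is a Lubin--Tate group for $g(\pi)$.
By \cite[Lemma 2]{LT65} there is an isomorphism $\eta_g:\cL\to\cL^g$ over $\cO_{\breve L}$, and we may assume that it sends $(\alpha_n)$ to $(g\alpha_n)$.
The formula defining $u$ then gives
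\begin{equation}\label{eq:gu}
g(u)=\eta_g(u).
\end{equation}
The special fibers of $\cL$ and $H$ both have height $h$, so there is an isomorphism $\iota:\cL\otimes\Fpbar\to G\otimes\Fpbar$ \cite{Haz78}.
Put $y=\iota(\bar u)$. By \eqref{eq:gu},
\[g(y)=c_g(y),\qquad c_g=\iota^g\circ\bar\eta_g\circ\iota^{-1}\in\cO_{\cD}^\times.\]
We embed $\At$ into $\Ainf$ by $Y\mapsto y$. Then $\Gal_K$ preserves $\At$ and acts on it through a homomorphism $\rho:\Gal_K\to\GG$.
In particular it preserves every $S_n$.
The next statement is a form of the classical embedding of the Weil group of $L/K$ into a division algebra.

\begin{proposition}\label{prop:tower}
The kernel of $\rho$ is $\Gal_{L_\infty}$.
The field $L_\infty$ has residue field $\Fq$ and contains the $p$-power roots of unity, and $L^\ab/L_\infty$ is unramified.
The completion $\widehat L_\infty$ is perfectoid, and $\At=W(\cO_{\widehat L_\infty^\flat})=\Ainf^{\Gal_{L_\infty}}$.
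\end{proposition}
\begin{proof}
The map $\rho$ factors through $\Gal(L^\ab/K)$; let $\Omega$ be its kernel in this group.
On the inertia subgroup $\cO_L^\times$ of $\Gal(L^\ab/L)$ we have $c_g=\iota[\chi(g)]\iota^{-1}$.
So the normal subgroups $\Omega$ and $\cO_L^\times$ meet trivially, and hence commute.
Conjugation on $\cO_L^\times$ is the natural action of $\Gal(L/K)$, so $\Omega\subset\Gal(L^\ab/L)$.
Therefore $\Omega$ injects into $\Gal(\Fpbar/\Fq)$.

Let $g_0$ be the image of $p\in L^\times$ under the reciprocity map.
It induces the $q$-th power map on $\Fpbar$, and $\chi(g_0)=\pi^e/p$.
The identity $\iota^{g_0}(T^q)=\iota(T)^q$ says that $\iota^{g_0}\circ[\pi^e]=[p]\circ\iota$. Thus $c_{g_0}=1$.
It follows that $g_0$ topologically generates $\Omega$, so the fixed field of $\Omega$ is $L_\infty$.
This gives the assertions on the residue field and on $L^\ab/L_\infty$.
The norm of $p$ is a power of $p$, so $g_0$ fixes the $p$-power roots of unity.
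Finally, $\widehat L_\infty$ is perfectoid because the completion of its unramified extension $L^\ab$ is.
The ring of integers of its tilt is $\Fpbar[[y^{1/p^\infty}]]^{g_0}=\Fq[[y^{1/p^\infty}]]$.
\end{proof}

We identify $\Gamma_0=\Gal(L_\infty/LF)$ with $\cO_L^\times$ through the restriction of $\chi$ to inertia.
It acts $W$-linearly on $S$, through the embedding $L\subset\cD$ defined by $\iota$.
Since $S_n$ is compact, its topology is induced from $\Ainf$, and so $\Gamma$ acts continuously on it.

\subsection{The element $\mu$}
Put $\breve S=\breve W[[X_0,\dots,X_{h-1}]]\subset\Ainf$ and $\breve S_n=\varphi^{-n}(\breve S)$.

\begin{lemma}\label{lem:u}
For large $n$, we have $u\in\breve S_n\otimes_{W(k_L)}\cO_L$.
\end{lemma}
\begin{proof}
Put $B=\breve S\otimes_{W(k_L)}\cO_L=\cO_{\breve L}[[X_0,\dots,X_{h-1}]]$.
Let $b\in T\cO_{\breve L}[[T]]$ lift $\iota^{-1}$, and put $\lambda=\log_{\cL}\circ\,b$.
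Since $b$ is a homomorphism modulo $\pi$, both $\lambda'$ and $\lambda(T+_HT')-\lambda(T)-\lambda(T')$ have bounded denominators.
That is, $\lambda$ is a quasi-logarithm of $H$.
The quasi-logarithms over $\breve F$, modulo series with bounded denominators, form a space of dimension $h$ (\cite{Fon77}, \cite[\S5.3]{Kat81}).
The series $\ell(T^{p^k})$ with $0\le k<h$ are quasi-logarithms and are visibly independent in this space.
Expanding $\lambda$ in an $\breve F$-basis of $\breve L$, we find $c_k\in\breve L$ such that $\lambda-\sum c_k\ell(T^{p^k})$ has bounded denominators.
Also $\ell(t_k)-\ell(X_0^{p^k})\in\ell(p\fa)\subset pS$. Therefore
\[z=\sum_kc_k\ell(t_k)-\lambda(X_0)\in B[1/p].\]
For large $m$ we have $\exp_{\cL}(p^mz)\in\pi B$. The element
\[v=[p^m](b(X_0))+_{\cL}\exp_{\cL}(p^mz)\in B\]
then satisfies $\log_{\cL}(v)=p^m\sum c_k\ell(t_k)$ and $v\equiv[p^m](u)\pmod{\pi\AinfL}$.

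Lift $g_0$ to $\Gal_L$, and let $\psi=\varphi_L^e\circ g_0^{-1}$.
This is an $\cO_{\breve L}$-linear automorphism of $\AinfL$ that agrees with $\varphi^h$ on $S$.
As $\varphi^h\ell(t_k)=p\ell(t_k)$, we have $\psi(v)=[p](v)$. We also have $\psi(u)=[p](u)$.
Hence $w=v-_{\cL}[p^m](u)\in\pi\AinfL$ satisfies $w=[p^j](\psi^{-j}w)\in\pi^{j+1}\AinfL$ for every $j$, and so $w=0$.
Thus $\varphi_L^{em}(u)=[\pi^{em}/p^m](v)\in B$.
\end{proof}

\begin{proposition}\label{prop:mu}
There are $n_0\ge0$ and $\mu\in S_{n_0}$ such that the following hold for all $n\ge n_0$, where $\xi=\varphi(\mu)/\mu$.
\begin{enumerate}
\item We have $\mu\At=([\epsilon]-1)\At$ and $\xi\in S_n$. The ideals $\mu S_n$ and $\xi S_n$ are $\Gamma$-stable.
\item The images of $\mu$ and $\xi$ in $S_n/p$ are nonzero elements of $R_n/p$.
\item We have $p\in(\mu,\xi)S_n$.
\end{enumerate}
In particular $\xi$ generates the kernel of $\tth$ on $\At$, and $\mu(0)=0$ and $\xi(0)\in pW^\times$.
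\end{proposition}
\begin{proof}
Let $\Nm:\AinfL\to\Ainf$ be the norm. Put
\[\mu'=\prod_{i=0}^{f-1}\varphi^{-i}(\Nm\,u),\qquad \zeta=u/\varphi_L^{-1}(u)=\pi+\varphi_L^{-1}(u)^{p^f-1}.\]
Then $\varphi(\mu')/\mu'=\varphi(\Nm\,\zeta)$. By Lemma \ref{lem:u}, this element and $\mu'$ lie in $\breve S_n$ for large $n$.
By \eqref{eq:gu}, the ideal $\mu'\breve S_n$ is $\Gal_K$-stable.

The element $\Nm\,\zeta$ lies in $\ker\theta$, and its image $\Nm\,\pi$ in $\breve W$ is $p$ times a unit. So it generates $\ker\theta$.
The same is true of $([\epsilon]-1)/\varphi^{-1}([\epsilon]-1)$.
Hence the unit $x=\mu'/([\epsilon]-1)$ of $W(\Cb)$ satisfies $\varphi(x)/x\in\Ainf^\times$.
Every unit of $\Ainf$ has the form $\varphi(w)/w$ with $w\in\Ainf^\times$, and $W(\Cb)^{\varphi=1}=\Zp$. Therefore $x\in\Ainf^\times$.

Increase $n$ by $h$. By Lemma \ref{lem:contract}, $\mu'$ is now congruent modulo $p$ to a nonzero series in the first variable $\varphi^{-n}(X_0)$.
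Let $\mu$ be the distinguished polynomial in this variable that generates $\mu'\breve S_n$.
The automorphism $g_0$ preserves this ideal and fixes the variables, so it fixes $\mu$.
Thus $\mu\in\breve S_n^{g_0}=S_n$, and (1) follows by taking invariants.
Increasing $n$ by $h$ again gives (2).

We have $p\in(\mu,\xi)\At$, because $\varphi([\epsilon]-1)/([\epsilon]-1)\equiv p$ modulo $[\epsilon]-1$.
By Lemma \ref{lem:approx}, for large $n$ there is $b\in S_n$ with $p-\mu b\in(p^2,\xi)S_n$. This gives (3).
\end{proof}

\subsection{The quotient by $\xi$}
The following result is the analogue for $S_n$ of \cite[Theorem 3.6]{Ber13}. As there, the proof uses the independence of the embeddings of $L$.

\begin{proposition}\label{prop:kernel}
For $n\ge n_0$, the kernel of $\tth:S_n\to\cO_C$ is $\xi S_n$.
\end{proposition}
\begin{proof}
Put $\vartheta=\theta\circ\varphi^{-n-1}$ and $\xi_1=\varphi^n(\xi)$. We must show that the kernel $\fq$ of $\vartheta$ on $S$ is $\xi_1S$.
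View $C$ as a $W$-algebra through $\vartheta$. Then $\vartheta$ is evaluation at a point $x$ of the open unit polydisc over $C$.

The functions $\ell(t_k)$ are local coordinates at $x$, since their Jacobian determinant is $p^{h-1}\prod\ell'(t_k)$.
Their $F$-span contains all the $\ell(x_a)$ and is isomorphic to $\cD$, with $\Gamma_0=\cO_L^\times$ acting by right multiplication.
As $L$ is a maximal subfield of $\cD$, their $\Qpbar$-span has a basis $(z_\tau)$, indexed by the embeddings $\tau:L\to\Qpbar$,
with $\gamma(z_\tau)=\tau(\gamma)z_\tau$.

We claim that at most one $z_\tau$ vanishes at $x$.
For $k\in\ZZ$ put $l_k=\ell(\{y^{p^k}\})\in\Bcris^+$. These elements are nonzero \cite[\S4.4]{FF18}, and they satisfy $\varphi(l_k)=l_{k+1}$ and $l_{k+h}=pl_k$.
The isocrystal of rank $h$ and slope $1/h$ is simple, so any $h$ consecutive $l_k$ are linearly independent over $\breve F$.
They are then linearly independent over $\Qpbar$ in $\BdR$.
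Substituting $l_{k-n-1}$ for $\ell(t_k)$ therefore turns $z_\tau$ into a nonzero element $z_\tau^\natural\in\BdR^+$ with $\theta(z_\tau^\natural)=z_\tau(x)$.
Let $a_1,\dots,a_h$ be a $\Zp$-basis of $\cO_L$. Passing to the basis $(z_\tau)$ shows that
\[\Delta=\det\bigl(\ell(x_{\Pi^ka_i})\bigr)_{0\le k<h,\ 1\le i\le h}\]
is a nonzero constant times $\prod z_\tau$. Frobenius shifts the rows, so $\varphi(\Delta)=\pm p\Delta$.
Hence $\prod z_\tau^\natural$ is a constant times a nonzero element of $(\Bcris^+)^{\varphi=p}$.
The latter space meets $\Fil^1\BdR$ in $\Qp\log[\epsilon]$, so the product is not in $\Fil^2\BdR$. This proves the claim.

Let $\Phi\in\fq$. Then $\Phi$ vanishes on the $\Gamma_0$-orbit of $x$.
Near $x$, this orbit contains the points with coordinates $((1+\tau(a))z_\tau(x))_\tau$ for all small $a\in L$.
The $\tau(a)$ are linearly independent linear forms in the $\Qp$-coordinates of $a$.
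So the Taylor series of $\Phi$ at $x$ vanishes identically under the substitution $z_\tau=(1+w_\tau)z_\tau(x)$, with independent variables $w_\tau$.
Since $\fq\neq0$, exactly one coordinate $z=z_{\tau_0}$ vanishes at $x$, and $z$ divides every element of $\fq$ in the ring $\widehat\cO=C[[X-x]]$.

As $\xi_1(0)\in pW^\times$, the ring $S/\xi_1$ is regular, hence a domain.
By Proposition \ref{prop:mu}(2), $\xi_1$ is a unit times a monic polynomial in $X_0$, so $S/\xi_1$ is finite free over $W[[X_1,\dots,X_{h-1}]]$.
If $\fq\ne\xi_1S$, then $\fq$ contains a nonzero $\Phi\in W[[X_1,\dots,X_{h-1}]]$.
But $\widehat\cO/\xi_1$ is free over $C[[X_1-x_1,\dots,X_{h-1}-x_{h-1}]]$, so $\Phi$ is a nonzerodivisor on it.
This is impossible, because $z$ divides both $\Phi$ and $\xi_1$.
\end{proof}

\begin{proposition}\label{prop:layers}
Let $L'\subset L_\infty$ be finite over $\Qp$. Then $\cO_{L'}\subset\tth(S_n)$ for large $n$.
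\end{proposition}
\begin{proof}
Write $\cO_{L'}=\Zp[\varpi]$. Let $E\in\Zp[T]$ be the minimal polynomial of $\varpi$, and choose $c$ such that $E'(\varpi)$ divides $p^c$.
We have $\At/\xi\cong\cO_{\widehat L_\infty}$.
By Lemma \ref{lem:approx}, for large $n$ there are $x,x'\in S_n/\xi$ with
\[\tth(x)\equiv\varpi,\qquad E(x)\equiv0,\qquad E'(x)x'\equiv p^c\pmod{p^{2c+1}},\]
where the last two congruences hold in $S_n/\xi$.
This ring is $p$-adically complete, so Newton's method gives a root of $E$ congruent to $x$ modulo $p^{c+1}$.
Its image under $\tth$ is a root congruent to $\varpi$ modulo $p^{c+1}$, and so equals $\varpi$.
\end{proof}

\section{From Wach modules to representations}\label{sec:V}
In this section and the next, fix a finite Galois extension $L'/K$ with $LF\subset L'\subset L_\infty$, and put $\Gamma'=\Gal(L_\infty/L')\subset\cO_L^\times$.
Crystallinity depends only on inertia, so Theorem \ref{intro:main} is the case $L'=LF$.
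We define Wach modules and show that they embed fully faithfully into lattices that are crystalline over $L'$.

\subsection{Definition of Wach modules}
\begin{definition}\label{def:wach}
Let $n\ge n_0$. An \emph{$L'$-Wach module} over $S_n$ is a finite free $S_n$-module $N$ with a continuous semilinear $\Gamma$-action
and an equivariant isomorphism $(\varphi^*N)[1/\xi]\cong N[1/\xi]$, such that $\Gamma'$ acts trivially on $N/\fa N$.
It has \emph{weights in $[a,b]$} if the image of $\varphi^*N$ lies between $\xi^bN$ and $\xi^aN$. We put
\[T(N)=(N\otimes_{S_n}W(\Cb))^{\varphi=1}.\]
\end{definition}

Since $\xi$ is a unit of $W(\Cb)$ and $\Cb$ is algebraically closed, $T(N)$ is a lattice with $T(N)\otimes W(\Cb)=N\otimes W(\Cb)$.
By Propositions \ref{prop:tower} and \ref{prop:mu}, $\mu S_n\otimes\Zp(-1)$ is a Wach module of weight $1$ with lattice $\Zp(-1)$.
Twisting by its powers, we may always assume that the weights lie in $[0,r]$.
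Then the matrix $P$ of $\varphi$ and the matrix $Q=\xi^rP^{-1}$ are both integral, and we say that $P$ has \emph{height at most $r$}. We set
\[s=r+1,\qquad \nu=\varphi(\mu)=\mu\xi.\]
The results of this section also hold, with the same proofs, for modules that carry only an action of $\Gamma'$, with $\Gal_{L'}$ in place of $\Gal_K$.

\subsection{Two lemmas on Frobenius}
The first lemma is standard (compare \cite[Lemma 4.26]{BMS18}).
The second is the contraction argument used for classical Wach modules in \cite{BLZ04}.

\begin{lemma}\label{lem:integral}
If $P\in M_d(\Ainf)$ and $U\in M_d(W(\Cb))$ satisfy $\varphi(U)=UP$, then $U\in M_d(\Ainf)$.
\end{lemma}
\begin{proof}
Suppose that $U=U_0+p^kU_1$ with $U_0\in M_d(\Ainf)$. Then $\varphi(U_1)-U_1P\in M_d(\Ainf)$.
The least valuation $v$ of an entry of $U_1$ modulo $p$ thus satisfies $pv\ge\min(v,0)$, so $v\ge0$. We conclude by induction on $k$.
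\end{proof}

Let $N$ have weights in $[0,r]$, and let $U$ express a basis of $N$ in a basis of $T(N)$.
We apply the lemma to $U$ and to the transpose of $\mu^rU^{-1}$, and obtain
\begin{equation}\label{eq:U}
U,\ \mu^rU^{-1}\in M_d(\Ainf).
\end{equation}

\begin{lemma}\label{lem:rigid}
Let $B$ be $S_n$ or $\At$, and let $P_1,P_2$ be square matrices over $B$ of height at most $r$.
Let $Z_0$ be a matrix over $B$ with $P_2\varphi(Z_0)\equiv Z_0P_1\pmod{\nu^s}$.
Then there is a unique matrix $Z\equiv Z_0\pmod{\mu^s}$ with $P_2\varphi(Z)=ZP_1$.
\end{lemma}
\begin{proof}
Write $P_2\varphi(Z_0)-Z_0P_1=\nu^sE$ and $Z=Z_0+\mu^sZ'$. The equation becomes
\[Z'=\xi\,(E+P_2\varphi(Z'))\,Q_1.\]
The ring $B$ is complete for a $\varphi$-stable ideal containing $\xi$: the maximal ideal of $S_n$, or the ideal $(p,\mu)$ of $\At$.
The right side is a contraction for this topology.
\end{proof}

\subsection{Crystallinity}
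Write $X=(X_0,\dots,X_{h-1})$ also for the variables of $S_n$.
For $c\ge1$, let $S_n^{[c]}$ be the $p$-adic completion of $W[X/p^c]$.
It contains $S_n$, and $\varphi$ and $\Gamma$ act on it because they preserve $\fa$.

\begin{lemma}\label{lem:jm}
Let $n\ge0$. Let $B$ be a $p$-torsion free, $p$-adically complete $S_n$-algebra in which $X_0$ is nilpotent modulo $p$.
For every large multiple $m$ of $h$, the map $\varphi^m:S_n\to B$ extends uniquely to a homomorphism $j_m:S_n^{[c]}\to B$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:contract} gives $\varphi^{hc}(\fa)\subset(X_0,p^c)$. Also $\varphi^{hk}(X_0)=[p^k](X_0)$ tends to zero in $B$.
Thus $\varphi^m(\fa)\subset p^cB$ for large $m$.
\end{proof}

The lemma applies to $\Acris$ and, for $n\ge n_0$, to $S_n/\mu^s$ by Proposition \ref{prop:mu}(2).
In both cases $j_m$ commutes with $\varphi$ and $\Gal_K$, by uniqueness.

\begin{proposition}\label{prop:cris}
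Let $N$ be an $L'$-Wach module, and put $V=T(N)[1/p]$ and $D=N/\fa N$.
Then $V$ is crystalline over $L'$, and $(V\otimes\Bcris)^{\Gal_{L'}}\cong D[1/p]$, compatibly with $\varphi$ and $\Gal(L'/K)$.
\end{proposition}
\begin{proof}
Assume that the weights lie in $[0,r]$. Choose $a\ge2$ with $\gamma=1+p^a\in\Gamma'$.
This element is central in $\Gamma$, and it acts on $\fa^j/\fa^{j+1}$ by the scalar $\gamma^j$. Moreover $G_\gamma\equiv1\pmod\fa$.
Solving degree by degree, we find a unique $\Sigma\in M_d(F[[X]])$ with $\Sigma(0)=1$ and $G_\gamma\gamma(\Sigma)=\Sigma$.
Its coefficients of degree $j$ have denominators dividing $\prod_{i=1}^j(\gamma^i-1)$, which divides $p^{(a+1)j}$.
Hence $\Sigma\in\GL_d(S_n^{[c]})$ for $c=a+2$.
The same recursion shows that the $\gamma$-invariants of $N\otimes F[[X]]$ map isomorphically to $D[1/p]$.
The inverse $\varsigma:D[1/p]\to N\otimes S_n^{[c]}[1/p]$ has matrix $\Sigma$, and it commutes with $\varphi$ and $\Gamma$ since $\gamma$ does.

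Let $B'$ be either $\Bcris$ or $(S_n/\mu^s)[1/p]$.
Every $\varphi^i(\xi)$ with $i\ge0$ is a unit of $B'$; in the second case this follows from Proposition \ref{prop:mu}(3).
Choose $m$ as in Lemma \ref{lem:jm} for both rings. Then
\begin{equation}\label{eq:kappa}
\kappa=(\varphi^m\otimes j_m)\circ\varsigma\circ\varphi^{-m}:D[1/p]\to N\otimes B'
\end{equation}
commutes with $\varphi$ and $\Gal_K$, and induces an isomorphism $D\otimes_WB'\cong N\otimes B'$.
By \eqref{eq:U} we have $N\otimes\Bcris=V\otimes\Bcris$. As $\Gal_{L'}$ acts trivially on $D$, the proposition follows.
\end{proof}

\subsection{Full faithfulness}
\begin{proposition}\label{prop:full}
For every $n\ge n_0$, the functor $N\mapsto T(N)$ on $L'$-Wach modules over $S_n$ is fully faithful.
\end{proposition}
\begin{proof}
Let $N_1,N_2$ have weights in $[0,r]$, and let $\alpha:T(N_1)\to T(N_2)$ be equivariant.
In bases of $N_1$ and $N_2$, it has matrix $Z=U_2^{-1}\alpha U_1$.
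The entries lie in $\Ainf[1/\mu]$, and $P_2\varphi(Z)=ZP_1$. It suffices to show that they lie in $S_n$.

Let $K_i$ be the matrix of \eqref{eq:kappa} for $N_i$.
By Proposition \ref{prop:cris}, $Z=K_2Z_DK_1^{-1}$ over $\Bcris$, where $Z_D$ is the matrix over $F$ of a $\varphi$-equivariant map $D_1[1/p]\to D_2[1/p]$.
The same formula defines a matrix over $(S_n/\mu^s)[1/p]$. Lift it to a matrix $Z_0$ over $S_n[1/p]$. Then
\[P_2\varphi(Z_0)\equiv Z_0P_1\pmod{\mu^s},\qquad Z_0\equiv Z\pmod{\Fil^s\BdR}.\]
For the second congruence, note that the $\varphi^i(\xi)$ with $i\ge0$ are units of $\BdR^+$, and that the two maps $j_m$ agree in $\BdR^+/\Fil^s$ by continuity.

We have $\varphi^{-1}(P_2)\,Z\,\varphi^{-1}(Q_1)=\varphi^{-1}(\xi^rZ)$. Its entries lie in $\Fil^r\BdR$, because $\varphi^{-1}(\mu)$ is a unit of $\BdR^+$.
Hence the entries of $\varphi^{-1}(P_2\varphi(Z_0)Q_1)$ also lie in $\Fil^r\BdR$.
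By Proposition \ref{prop:kernel}, $P_2\varphi(Z_0)Q_1$ is divisible by $\xi^r$ over $S_n[1/p]$.
So $Z_1=P_2\varphi(Z_0)P_1^{-1}$ has entries in $S_n[1/p]$.
It is congruent to $Z_0$ modulo $\mu^s$, and therefore $P_2\varphi(Z_1)\equiv Z_1P_1\pmod{\nu^s}$.
After clearing powers of $p$, Lemma \ref{lem:rigid} gives a matrix $Z_2\equiv Z_0\pmod{\mu^s}$ over $S_n[1/p]$ with $P_2\varphi(Z_2)=Z_2P_1$.
The matrix $U_2(Z-Z_2)U_1^{-1}$ is fixed by $\varphi$, so its entries lie in $\Qp$.
By \eqref{eq:U} they also lie in $\Fil^{s-r}\BdR=\Fil^1\BdR$. Thus $Z=Z_2$.

It remains to remove the denominators. Suppose that $k\ge1$ is minimal such that $Z'=p^kZ$ has entries in $S_n$, and that $Z$ does not.
The entries of $Z'$ lie in $S_n\cap p\At$. By Lemma \ref{lem:contract} and the injectivity of $R_n/p\to\At/p$, we get $\varphi^h(Z')\equiv0\pmod{pS_n}$.
Iterating the Frobenius equation gives $Z'P_1\varphi(P_1)\cdots\varphi^{h-1}(P_1)\equiv0\pmod{pS_n}$.
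Each $\det\varphi^i(P_1)$ is nonzero in the domain $S_n/p$, so $Z'\equiv0\pmod{pS_n}$. This is a contradiction.
\end{proof}

\section{From representations to Wach modules}\label{sec:N}
Let $T$ be a lattice of rank $d$ which is crystalline over $L'$, with weights in $[0,r]$. We construct its Wach module.
We keep $s=r+1$ and put $s'=s+r$.
In this section, \emph{bounded} means bounded independently of $T$ and $d$, for fixed $L'$ and $r$.

Fix $n_1\ge n_0$ with $\cO_{L'}\subset\tth(S_{n_1})$.
For $n\ge n_1$, let $\fB_n$ and $\fB$ be the $\xi$-adic completions of $S_n[1/p]$ and $\At[1/p]$.
Propositions \ref{prop:kernel} and \ref{prop:layers} give an embedding $L'\to\fB_n/\xi$.
It lifts uniquely to an embedding $L'\to\fB_n$, whose image is fixed by $\Gamma'$ and whose restriction to $W$ is $\sigma$.
By Proposition \ref{prop:mu}(3), for all $i,j$ we have
\begin{equation}\label{eq:crt}
(S_n/\mu^i\xi^j)[1/p]=(S_n/\mu^i)[1/p]\times\fB_n/\xi^j,
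\end{equation}
and the two idempotents are represented in $p^{-i-j}S_{n_1}$. The same holds for $\At$.

\subsection{The module over the perfect ring}
By \cite[Theorem 5.6]{BS23}, $T|_{\Gal_{L'}}$ is the \'etale realization of a prismatic $F$-crystal $\cE$ in vector bundles on $\cO_{L'}$.
The map $\tth$ makes $(\At,(\xi))$ an object of the absolute prismatic site of $\cO_{L'}$, on which $\Gamma'$ acts.
Put $M=\cE(\At)$. This is a finite free $\At$-module with an action of $\Gamma'$, an equivariant isomorphism $(\varphi^*M)[1/\xi]\cong M[1/\xi]$,
and an identification
\[M\otimes W(\Cb)=T\otimes W(\Cb)\]
compatible with $\varphi$ and $\Gal_{L'}$.
The Breuil--Kisin--Fargues module $M\otimes\Ainf$ is the one attached to $T$ and the lattice $\mathbb{D}_{\mathrm{dR}}\otimes\BdR^+$ \cite[\S5]{BS23}.
So the exponents of the elementary divisors of Frobenius at $\xi$ are the weights of $T$.
In particular the image $M'$ of $\varphi^*M$ satisfies $\xi^rM\subset M'\subset M$.

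The augmentation is a map of prisms $(\At,(\xi))\to(W,(p))$. Put $D=M\otimes W=\cE(W)$.
The group $\Gamma'$ acts trivially on $D$, and both $\varphi_D$ and $p^r\varphi_D^{-1}$ preserve $D$.

\begin{lemma}\label{lem:constant}
There is an isomorphism
\[\kappa:D\otimes_W(\At/\mu^{s'})[1/p]\cong(M/\mu^{s'})[1/p]\]
commuting with $\varphi$ and $\Gamma'$, such that $\kappa$ and $\kappa^{-1}$ have bounded denominators.
\end{lemma}
\begin{proof}
The ring $B=\At/\mu^{s'}$ is $p$-torsion free and $p$-adically complete, and it has a Frobenius lift. So $(B,(p))$ is a prism.
Write $\xi=[\bar\xi]+pw$ with $w$ a unit, and let $m$ be a large multiple of $h$.
Then $[\bar\xi]^{p^m}\in p^2B$, so $\varphi^m:(\At,(\xi))\to(B,(p))$ is a map of prisms.
For large $m$, the resulting map $\cO_{L'}\to B/p$ kills a uniformizer, and equals the composite $\cO_{L'}\to W/p\subset B/p$.
Thus the inclusion $W\subset B$ is a morphism in the prismatic site.
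The crystal property gives an isomorphism $D\otimes_WB\cong(\varphi^{m*}M)\otimes B$, compatible with $\varphi$ and $\Gamma'$.
Compose it with the iterated Frobenius $\varphi^{m*}M\to M$.
Each $\varphi^i(\xi)$ divides $p^{s'}$ in $B$, so the composite has an inverse with denominator dividing $p^{s'rm}$.
The integer $m$ does not depend on $T$.
\end{proof}

Pulling $\kappa$ back along $\varphi:\At/\mu^{s'}\cong\At/\nu^{s'}$ gives a $\Gamma'$-equivariant isomorphism
\[\kappa':D\otimes_{W,\sigma}(\At/\nu^{s'})[1/p]\cong(M'/\nu^{s'})[1/p].\]
Put $\Xi_0=D\otimes_{W,\sigma}\fB=(D\otimes_WL')\otimes_{L'}\fB$.
Through $\kappa'$, the module $(M/\xi^sM')[1/p]$ becomes a $\Gamma'$-stable submodule of $\xi^{-r}\Xi_0/\xi^s\Xi_0$.
It equals $\Xi/\xi^s\Xi_0$ for a $\Gamma'$-stable $\fB$-lattice $\Xi$ with $\Xi_0\subset\Xi\subset\xi^{-r}\Xi_0$.

For a finite-dimensional $L'$-vector space $D'$, every $\Gal_{L'}$-stable $\BdR^+$-lattice in $D'\otimes_{L'}\BdR$
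is $\Fil^0(D'\otimes\BdR)$ for a filtration on $D'$ \cite[\S10.4]{FF18}.
We apply this after the faithfully flat base change $\varphi^{-1}:\fB\to\BdR^+$.
Choose an $\cO_{L'}$-basis $d_1,\dots,d_d$ of $D\otimes_W\cO_{L'}$ adapted to the filtration. Then
\begin{equation}\label{eq:Xi}
\Xi=\bigoplus_j\fB\,\xi^{-r_j}d_j,\qquad 0\le r_j\le r.
\end{equation}
We also fix a $W$-basis $\delta_1,\dots,\delta_d$ of $D$.

\subsection{Bounding the level}
Consider the three $p$-torsion free modules
\[\Lambda=M/\mu^{s'}\xi^sM',\qquad\Lambda_1=M/\mu^{s'}M,\qquad\Lambda_2=M'/\nu^{s'}M'.\]
Using $\kappa$, $\kappa'$, \eqref{eq:crt} and the bases $(\delta_j)$ and $(\xi^{-r_j}d_j)$, we view them as submodules of $J[1/p]$, $J_1[1/p]$ and $J_2[1/p]$, where
\[J_1=(\At/\mu^{s'})^d,\qquad J_2=(\At/\nu^{s'})^d,\qquad J=J_1\oplus\bigoplus_j\At/\xi^{s+r_j}.\]
Each of the three determines the next, cyclically.
\begin{enumerate}
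\item[(a)] $\Lambda_1$ is the projection of $\Lambda$ to $J_1[1/p]$.
\item[(b)] $\Lambda_2$ is obtained from $\Lambda_1$ by applying $\varphi$ to the coordinates.
\item[(c)] $\Lambda=\Psi^{-1}(\Lambda_2)$, where $\Psi:J[1/p]\to J_2[1/p]$ is induced by $\xi^r:M\to M'$.
\end{enumerate}
Statement (c) holds because $\xi^r:\Lambda\to\Lambda_2$ is injective and its cokernel $M'/\xi^rM$ is $p$-torsion free.

On the first factor of \eqref{eq:crt}, $\Psi$ is $\xi^r\varphi_D^{-1}$. On the second, it sends $\xi^{-r_j}d_j$ to $\xi^{r-r_j}d_j$.
The image of $\cO_{L'}$ in $(S_{n_1}/\xi^{s'})[1/p]$ has bounded denominators.
By Lemma \ref{lem:constant}, (b) and (c), there is therefore a bounded integer $c$ with two properties.
First, $\Psi$ is given by a matrix over $p^{-c}S_{n_1}$.
Second, $p^cJ\subset\Lambda\subset p^{-c}J$, and likewise for $\Lambda_1$ and $\Lambda_2$.
We say that one of these modules has \emph{level $m$} if it is generated over $\At$ by vectors with coordinates in $p^{-c}R_m$.

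\begin{proposition}\label{prop:level}
The module $\Lambda$ has level $m_0=n_1+3hc$.
\end{proposition}
\begin{proof}
It is finitely generated and contains $p^cJ$, so it has level $m$ for all large $m$, by Lemma \ref{lem:approx}(2).
Suppose that it has level $m>m_0$. We show that it has level $m-1$.

By (a), $\Lambda_1$ has level $m$. Since $\varphi(R_m)=R_{m-1}$, (b) shows that $\Lambda_2$ has level $m-1$.
By (c), $\Lambda/p^{2c}J$ is the kernel of
\[\Psi:p^{-c}J/p^{2c}J\to p^{-2c}J_2/\Lambda_2.\]
This is a map of modules over $\overline A=\At/(p^{3c},\nu^{s'})$.
By Lemma \ref{lem:approx}(1), the presentations of both modules and the matrix of the map have entries in $\overline R_{m-1}$,
and $\overline A$ is faithfully flat over $\overline R_{m-1}$.
So the map and its kernel are obtained by base change from $\overline R_{m-1}$. Hence $\Lambda$ has level $m-1$.
\end{proof}

\subsection{Descent}
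\begin{proposition}\label{prop:descent}
There is a bounded integer $n$ such that $M$ has a basis in which the matrices $P$, $\xi^rP^{-1}$ and $G_\gamma$, for all $\gamma\in\Gamma'$, have entries in $S_n$.
\end{proposition}
\begin{proof}
We first descend modulo $\nu^s$ with $p$ inverted, then remove the denominators, and finally lift.

For $n\ge n_1$, put $B_n=S_n/\nu^s$ and $\Xi_n=\bigoplus_j\fB_n\xi^{-r_j}d_j$, and define
\[\mathcal N_n=\bigl(D\otimes_W(S_n/\mu^s)[1/p]\bigr)\oplus\Xi_n/\xi^s\Xi_n.\]
This is a free $B_n[1/p]$-module with basis $f_j=(\delta_j,\xi^{-r_j}d_j)$. The group $\Gamma'$ acts on it, and commutes with the semilinear map
\[\varphi(\delta\otimes x,\ast)=(\varphi_D(\delta)\otimes\varphi(x),\ \delta\otimes\varphi(x)).\]
By construction, $\kappa$ and $\kappa'$ identify $\mathcal N_n\otimes_{S_n}\At$ with $(M/\nu^s)[1/p]$, compatibly with $\varphi$ and $\Gamma'$.
In the basis $f$, the matrix $P_f$ of $\varphi$ and the matrices of all $\gamma\in\Gamma'$ have bounded denominators.
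There is also a matrix $Q_f$ with bounded denominators such that $P_fQ_f=\xi^r$.

The module $M/\nu^s$ is a quotient of $\Lambda$, and $\At$ is local.
By Proposition \ref{prop:level}, $M$ has a basis $e$ that reduces to $fU$, with $U\in p^{-c'}M_d(B_{m_0})$ and $c'$ bounded.
We may assume that the image of $U$ over $(\At/\nu^s)[1/p]$ has an inverse with denominator dividing $p^{c'}$.
The linear equation $(p^{c'}U)U'=p^{2c'}$ is then solvable over $\At/(p^{2c'+1},\nu^s)$.
By Lemma \ref{lem:approx}(1) and (3), it is solvable over $B_n/p^{2c'+1}$ for a bounded $n$.
As $B_n$ is $p$-adically complete, $U$ is invertible over $B_n[1/p]$, and its inverse has bounded denominators.

Let $\overline P$, $\overline Q$ and $\overline G_\gamma$ be the matrices obtained from the preceding ones in the basis $fU$ of $\mathcal N_n$.
They have bounded denominators, and
\[\overline P\,\overline Q=\xi^r,\qquad \overline G_\gamma\gamma(\overline P)=\overline P\varphi(\overline G_\gamma).\]
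Their images over $(\At/\nu^s)[1/p]$ are the reductions of the matrices $P$, $Q$ and $G_\gamma$ of $M$ in the basis $e$, and so are integral.
By Lemma \ref{lem:approx}(3), they all have entries in $B_n$ after a bounded increase of $n$.

Lift $\overline P$ and $\overline Q$ to matrices $P'$ and $Q'$ over $S_n$.
Then $P'Q'\in\xi^r(1+\xi\mu^sM_d(S_n))$, so $P'$ has height at most $r$.
Apply Lemma \ref{lem:rigid} over $S_n$ to $\gamma(P')$, $P'$ and a lift of $\overline G_\gamma$. We obtain $G'_\gamma\in M_d(S_n)$ with
\begin{equation}\label{eq:Gprime}
G'_\gamma\gamma(P')=P'\varphi(G'_\gamma),\qquad G'_\gamma\equiv G_\gamma\pmod{\mu^s\At}.
\end{equation}
Over $\At$ we have $P\equiv P'\pmod{\nu^s}$. The same lemma gives $Z\equiv1\pmod{\mu^s}$ with $P\varphi(Z)=ZP'$.
In the basis $eZ$ of $M$, the matrix of $\varphi$ is $P'$.
The matrix $Z^{-1}G_\gamma\gamma(Z)$ of $\gamma$ satisfies both conditions in \eqref{eq:Gprime}. By uniqueness, it equals $G'_\gamma$.
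\end{proof}

\subsection{The main equivalence}
\begin{theorem}\label{thm:main}
Let $L'/K$ be finite Galois with $LF\subset L'\subset L_\infty$, and let $a\le b$.
For all $n$ sufficiently large in terms of $L$, $L'$ and $b-a$, the functor $N\mapsto T(N)$ is an equivalence
from $L'$-Wach modules over $S_n$ with weights in $[a,b]$
to $\Gal_K$-lattices that are crystalline over $L'$ with weights in $[a,b]$.
\end{theorem}
\begin{proof}
By twisting, assume that $[a,b]=[0,r]$. Let $n$ be at least the bound of Proposition \ref{prop:descent}.
Given $T$, let $N\subset T\otimes W(\Cb)$ be the $S_n$-span of the basis found there.
The group $\Gamma'$ acts trivially on $N/\fa N=D$.
The action on $N$ is continuous, because $N$ is compact and so carries the topology induced from $T\otimes W(\Cb)$.
Thus $N$ is a Wach module with an action of $\Gamma'$ only, and its lattice is $T|_{\Gal_{L'}}$.
The same is true of $g(N)$ for every $g\in\Gal_K$.
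Proposition \ref{prop:full}, applied to the identity of $T$, gives $g(N)=N$.
So $N$ is an $L'$-Wach module with weights in $[0,r]$, and $T(N)=T$.

Conversely, let $N$ be an $L'$-Wach module with weights in $[0,r]$. By Proposition \ref{prop:cris}, $T(N)$ is crystalline over $L'$.
By the first part, $T(N)$ has a Wach module over some $S_{n'}$ with $n'\ge n$, whose elementary divisors at $\xi$ are given by the weights of $T(N)$.
By Proposition \ref{prop:full}, this module is $N\otimes S_{n'}$. So the weights of $T(N)$ lie in $[0,r]$.
The functor is therefore well defined and essentially surjective, and it is fully faithful by Proposition \ref{prop:full}.
\end{proof}

\section{Representations of finite height}\label{sec:height}
We now determine the de Rham representations that have finite height over $S$.
We then compare $S$ with the period algebras of \cite{Kiy26}.

\subsection{The finite height criterion}
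\begin{theorem}\label{thm:height}
Let $T$ be a lattice in a de Rham representation $V$ of $\Gal_K$. The following are equivalent.
\begin{enumerate}
\item The representation $V$ becomes crystalline over a finite abelian extension of $L$.
\item The module $T\otimes W(\Cb)$ has a basis fixed by $\Gal_{L_\infty}$ whose $S$-span is stable under $\varphi$ and $\Gamma$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (1). Since $L^\ab/L_\infty$ is unramified, $V$ is crystalline over some $L'$ as in Theorem \ref{thm:main}.
Let $N$ be the Wach module of $T$ over some $S_n$. For large $k$, the module $\mu^kN$ is stable under $\varphi$.
Its image under the automorphism $\varphi^n$ of $T\otimes W(\Cb)$ is a free $S$-module as required in (2).

Assume (2), and let $N$ be the $S$-span, with Frobenius matrix $P$. By Lemma \ref{lem:integral}, $N\subset T\otimes\Ainf$.
We will find an abelian representation inside $V\otimes\Bcris^+$ that spans $V\otimes\BdR$, and show that it is de Rham.

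First, $\varphi$ is bijective on $D=(N/\fa N)[1/p]$. Indeed, let $\gamma=1+p^2\in\Gamma_0$ and $g=\det G_\gamma\in S^\times$.
Let $j$ be the $\fa$-adic order of the nonzero series $\det P$.
The leading terms of the identity $g\,\gamma(\det P)=\varphi(g)\det P$ give $\gamma^jg(0)=\sigma(g(0))$.
Taking norms to $\Zp$ gives $\gamma^{jh}=1$, so $j=0$.

Let $\cT=S_0^{[1]}[1/p]$. Since $\varphi^h(X_i)\equiv pX_i\pmod{\fa^2}$, we have $\varphi^h(X_i/p)\in pS_0^{[1]}$.
So $\varphi^h$ is a compact operator on the $\Qp$-Banach space $N\otimes\cT$.
Let $E$ be the characteristic polynomial over $\Qp$ of $\varphi^h$ on $D$; we have just seen that $E(0)\ne0$.
By Riesz theory \cite{Ser62}, for large $k$ the space $N\otimes\cT$ is the direct sum of the kernel $\cU_0$ and the image of $E(\varphi^h)^k$,
and $\cU_0$ is finite-dimensional.
The space $\cU_0$ is stable under $F$, $\varphi$ and $\Gamma$, and it maps onto $D$.

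Let $\cU$ be the image of $\cU_0$ under the map $\varphi^m\otimes j_m:N\otimes\cT\to V\otimes\Bcris^+$ given by Lemma \ref{lem:jm}.
It is a finite-dimensional $F$-vector space, stable under $\varphi$, on which $\Gal_L$ acts through the abelian group $\Gal(L_\infty/L)$.
Lifts to $\cU_0$ of a basis of $D$ have a determinant $\Phi\in\cT$ with $\Phi(0)\neq0$.
Then $j_m(\Phi)\ne0$, because its image in $\breve F$ is $\Phi(0)$. Therefore $\cU$ spans $V\otimes\BdR$ over $\BdR$.

We show that $\cU$ is de Rham. Put $L_1=LF$.
Call a finite-dimensional $L_1$-linear representation $Z$ of $\Gal_{L_1}$ admissible if $Z\otimes_{L_1}\BdR$ has an invariant basis.
This property passes to sums, duals and subquotients.
Suppose that $Z\subset\BdR$ is abelian and generated by one vector.
Then its algebra of equivariant endomorphisms has dimension $\dim Z$.
Composing these with the inclusion gives $\dim Z$ independent equivariant maps $Z\to\BdR$, so $Z$ is admissible.
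Since $V$ is de Rham, $\cU\otimes_FL_1$ embeds equivariantly into $V\otimes\BdR\cong\BdR^d$.
It is thus a subquotient of a sum of such $Z$, and it is admissible.
The map $\varphi$ is an equivariant $\sigma$-semilinear bijection of $\cU$, so all the twists $\cU\otimes_{F,\sigma^i}L_1$ are admissible too.
Their sum is $\cU\otimes_{\Qp}L_1$. Hence $\cU$ is de Rham.

An abelian Hodge--Tate representation of $\Gal_L$ is locally algebraic, by theorems of Tate and Sen (\cite[Chapter III]{Ser68}, \cite{Sen73}).
This means that it agrees, on an open subgroup of the inertia group $\cO_L^\times$, with the composite of $\chi$ and an algebraic representation of $\mathrm{Res}_{L/\Qp}\mathbb G_m$.
Such a composite is crystalline. So $\cU$ is crystalline over a finite abelian extension $L''$ of $L$.
The space $\cU\otimes_{\Qp}\Bcris$ then has a $\Gal_{L''}$-invariant basis.
Its image in $V\otimes\Bcris$ consists of invariant vectors that span $V\otimes\BdR$. Thus $V$ is crystalline over $L''$.
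\end{proof}

\subsection{Formal groups of absolute height at least two}
Let $H'$ be a one-dimensional formal group of finite height over $\Zp$, with absolute height $n$, torsion field $K_\infty$ and Galois group $\Gamma_{H'}$.
Its period algebra $\cA_{H'}$ is a complete local ring with commuting actions of $\varphi$ and $\Gamma_{H'}$ and an equivariant map to $\Ainf$ \cite[\S3.4]{Kiy26}.
Its image in $\cO_{\Cb}$ is a power series ring $o=k[[t_1,\dots,t_n]]$ over a finite field, in the reduced periods of a basis of the Tate module \cite[\S7.1]{Kiy26}.
Inertia has open image in $\GL_n$ of the endomorphism field \cite{Sen73}.

A \emph{model} of a lattice $T$ is a finite free $\cA_{H'}$-module $N$ with commuting semilinear actions of $\varphi$ and $\Gamma_{H'}$
and an equivariant isomorphism $N\otimes W(\Cb)\cong T\otimes W(\Cb)$.
A model in the sense of \cite[\S6.2]{Kiy26} gives one in this sense.
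The next proof adapts the use of Hasse derivatives in \cite[\S7.1]{Kiy26}.

\begin{proposition}\label{prop:negative}
Assume that $n\ge2$. If $T$ has a model over $\cA_{H'}$, then $T|_{\Gal_{K_\infty}}$ is unramified.
In particular, some crystalline lattices have no such model.
\end{proposition}
\begin{proof}
The image of $\det P$ generates a nonzero $\Gamma_{H'}$-stable ideal of $o$.
Suppose that it has a prime factor $\Phi$. The ideal $(\Phi)$ is stable under an open subgroup.
As $n\ge2$, some $t_j$ is not in $(\Phi)$. Fix $i$.
For all large $m$, the open subgroup contains the substitution $t_i\mapsto t_i+_{H'}[p^m](t_j)$ that fixes the other variables.
It moves $t_i$ by an element $\varepsilon_m$ which is a unit times a power of $t_j$, with exponent tending to infinity.
In the domain $o/\Phi$ we have $\varepsilon_m\ne0$ and
\[\sum_{l\ge1}(\partial_i^{[l]}\Phi)\,\varepsilon_m^l=0,\]
where the $\partial_i^{[l]}$ are the Hasse derivatives.
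The first nonzero coefficient would be divisible by every $\varepsilon_m$, contrary to Krull's intersection theorem.
So $(\Phi)$ is stable under all Hasse derivatives, which is impossible for a nonzero proper ideal.

Hence $P$ is invertible. By Lemma \ref{lem:integral}, $N\otimes\Ainf=T\otimes\Ainf$, and so $N\otimes\breve W=T\otimes\breve W$.
The inertia group of $K_\infty$ acts trivially on the left side. This proves the first assertion.
For the second, take the Kummer extension of $\Zp$ by $\Zp(1)$ attached to $1+p$.
It is crystalline, and the Lie algebra of its inertia image is nonabelian of dimension two.
That algebra is not a quotient of the reductive Lie algebra of $\Gamma_{H'}$.
\end{proof}

\end{document}
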